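\documentclass[11pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ht}{ht}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fq}{\mathfrak q}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
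\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\title[Powers of elliptic curves and unlikely intersections]{Powers of elliptic curves and unlikely intersections in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $g\geq 3$ be odd. We prove the Zilber--Pink conjecture for the points isogenous to a power of an elliptic curve on three classes of subvarieties of $\A_g$ over $\Qb$: complete subvarieties, Hodge generic subvarieties of dimension less than $g$ and toric rank at most one, and Hodge generic curves. For $g=3$ this makes a theorem of Daw and Papas unconditional and extends it to a class of surfaces that includes all complete ones. The proof compares the period theorem with an estimate of Runge type.
\end{abstract}
\maketitle

\section{Introduction}

For a closed irreducible subvariety $V\subset\A_g$ put
$$\Sha(E^g,V):=\{s\in V(\CC): A_s\text{ is isogenous to the $g$-th power of an elliptic curve}\}.$$
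These points lie on special curves. If $V$ is Hodge generic of codimension at least $2$, the Zilber--Pink conjecture therefore predicts that they are not Zariski dense in $V$.

Daw and Papas \cite[Theorem 1.1]{DP} proved this for curves in $\A_3$ over $\Qb$ under two hypotheses. The curve must contain a point isogenous to $E_1\times E_2\times E_3$, with $E_1$ a CM curve and $E_2,E_3$ non-isogenous non-CM curves over $\Q$, and the Lang--Trotter conjecture must hold for the pair $(E_2,E_3)$. We remove both hypotheses and allow $V$ to have higher dimension.

Let $\A_g^*=\A_g\sqcup\A_{g-1}\sqcup\dots\sqcup\A_0$ be the Baily--Borel compactification. The \emph{toric rank} $r(V)$ is the largest $r$ such that the closure of $V$ meets $\A_{g-r}$. Thus $r(V)=0$ exactly when $V$ is complete.

\begin{theorem}\label{main}
Let $g\geq3$ be odd and let $V\subset\A_g$ be a closed irreducible Hodge generic subvariety defined over $\Qb$. Assume that either
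\begin{enumerate}
\item $\dim V=1$, or
\item $\dim V\leq g-1$ and $r(V)\leq1$.
\end{enumerate}
Then $\Sha(E^g,V)$ lies in a finite union of proper special subvarieties of $\A_g$. In particular it is not Zariski dense in $V$, and it is finite if $V$ is a curve.
\end{theorem}

For complete subvarieties we need neither genericity nor a bound on the dimension, and we obtain all that the conjecture predicts about these points.

\begin{theorem}\label{complete}
Let $g\geq3$ be odd and let $V\subset\A_g$ be a complete irreducible subvariety defined over $\Qb$. Then $\Sha(E^g,V)$ is covered by finitely many irreducible subvarieties of $V$, each of codimension at most one in a special subvariety.
\end{theorem}

\begin{cor}\label{surfaces}
A complete Hodge generic surface in $\A_3$ defined over $\Qb$ contains only finitely many points isogenous to the cube of a non-CM elliptic curve.
\end{cor}

\begin{remark}
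The boundary of $\A_g^*$ has codimension $g$. Hence general complete intersections of large degree and of dimension at most $g-1$ are complete, even if they are made to pass through a given finite subset of $\A_g(\Qb)$. So in each of these dimensions the theorems apply to Hodge generic varieties with arbitrarily many points of the kind considered.

We do not prove the prediction for every $V$. Section~\ref{beyond} explains where the parity of $g$ and the condition on $r(V)$ enter.
\end{remark}

\subsection{Large Galois orbits and height bounds}
Let $\Sha^\circ(V)$ be the set of algebraic non-CM points of $\Sha(E^g,V)$. Write $d(s)=[\Q(s):\Q]$ and $h(s)=\max\{1,h_F(A_s)\}$, where $h_F$ is the stable Faltings height. The theorems above follow from the next one by the Pila--Zannier strategy.

\begin{theorem}\label{height}
Let $g\geq 3$ be odd.
\begin{enumerate}
\item If $V$ is as in Theorem~\ref{complete}, then $h(s)\ll d(s)^{g-1}$ for all $s\in\Sha^\circ(V)$.
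\item If $V$ is as in Theorem~\ref{main}, there are $c>0$ and a finite union $\CZ$ of proper special subvarieties such that $h(s)\ll d(s)^c$ for all $s\in\Sha^\circ(V)\setminus\CZ$.
\end{enumerate}
\end{theorem}

The idea is as follows. The special curve through $s$ is a modular curve of some level $N$, and the period theorem gives roughly $N^{1/2}\ll d(s)h(s)$. On the other hand, the height of an elliptic curve is the sum of its proximities to the cusp. If $V$ is complete then $A_s$ stays away from the boundary at every place. This limits how close a well chosen elliptic factor can come to the cusp, and gives roughly $h(s)\ll N^{\lfloor g/2\rfloor/g}$. For odd $g$ this exponent is smaller than $1/2$, and we get $d(s)\gg N^{1/(2g)}$.

\subsubsection{Comparison with existing results}
Most known height bounds of this kind concern curves and come from Andr\'e's $G$-functions method \cite{And}. Curves meeting suitable parts of the boundary are treated by Daw--Orr \cite{DO} and Urbanik \cite{Urb}. With a center in the interior, supersingular places are the obstacle in \cite{DOP}, and they are the reason for the Lang--Trotter hypothesis in \cite{DP}. This obstacle has since been overcome for curves in $\A_2$ by OpenAI \cite{OAI} and for curves in $Y(1)^3$ by Papas \cite{Pap}.

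All of these arguments measure the height by the proximity to a fixed point, which is possible only on a curve. The main new content here is in dimension at least two. We include all curves in Theorem~\ref{main} so that it contains the theorem of \cite{DP}. For curves with $r(V)=g$ we quote the height bound of \cite{DO}, and otherwise we use no $G$-functions.

Playing a Runge estimate against an isogeny estimate is the strategy of Bilu and Parent \cite{BP} for Serre's uniformity problem. Runge's method on Siegel varieties was developed by Le Fourn \cite{LF2}. Our counting argument follows Habegger--Pila \cite{HP} and Daw--Ren \cite{DR}.

\subsection{Outline of the paper}
Section~\ref{lattices} defines the level and selects the elliptic factor. Section~\ref{background} collects facts on the boundary and on weakly special subvarieties. Section~\ref{estimates} proves the arithmetic estimates, and Section~\ref{applications} deduces the results stated above.

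\subsection{Notation}
We regard $\Qb$ as a subfield of $\CC$ and fix a number field $K_0$ over which $V$ is defined. Implied constants and exponents $c$ depend only on $g$ and $V$, and may change from line to line. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. We write $h_W$ for the Weil height.

The degree of an abelian subvariety $B$ of a polarized abelian variety $A$ is the top self-intersection of the polarization on $B$. An isogeny of degree $n$ changes $h_F$ by at most $\frac12\log n$, and $h_F(B)\leq h_F(A)+O(\log(2\deg B))$; see \cite[\S2.3]{GR}. For an elliptic curve, $\max\{1,h_F(E)\}\asymp\max\{1,h_W(j(E))\}$ by \cite[Proposition 2.1]{Silv}.

\section{Basics on period lattices}\label{lattices}

\subsection{The level}\label{level}
Let $s\in\Sha^\circ(\A_g)$ and $A=A_s$. Choose a number field $K$ with $[K:\Q]\ll d(s)$ over which $A$, its polarization and its $3$-torsion points are defined. All endomorphisms of $A$ are then defined over $K$ \cite{Silb}, and hence so are all abelian subvarieties of its powers.

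Let $\Lambda=H_1(A(\CC),\Z)$, with its unimodular Riemann form $\psi$. If $A$ is isogenous to $E^g$, then
$$\Lambda_\Q=W\otimes U,\qquad W=H_1(E(\CC),\Q),\quad U=\Hom(E,A)\otimes\Q,\qquad \psi=\psi_E\otimes q .$$
Here $q$ is the positive definite form whose value at $u\in\Hom(E,A)$ is the degree of the pullback of the polarization to $E$. The commutant of $\End(A)$ in $\End(\Lambda_\Q)$ is $\B=\End(W)\cong M_2(\Q)$. The $\psi$-adjoint of $x\in\B$ is $\tr(x)-x$, where $\tr$ is the reduced trace, so every order of $\B$ is stable under adjoints.

\begin{definition}
The \emph{level} $N(s)$ is the index of $\CO=\B\cap\End(\Lambda)$ in any maximal order containing it.
\end{definition}

The order $\CO\otimes\Z_\ell$ is the commutant of $\End(A)$ in $\End(T_\ell A)$. Hence conjugate points have the same level, and $\mathrm{Gal}(\Qb/K)$ acts on $T_\ell A$ through $\CO\otimes\Z_\ell$.

\subsection{Choice of the elliptic factor}
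For a maximal order $\M$, write $\Lambda^\M$ for the largest $\M$-stable sublattice of $\Lambda$.

\begin{lemma}\label{local}
Let $\Lambda$ be a $\Z_p$-lattice in $(\Q_p^2)^g$, with $g\geq1$. Let $\CO=\{x\in M_2(\Q_p):x\Lambda\subset\Lambda\}$ have index $N$ in a maximal order. Then there is a maximal order $\M\supset\CO$ with
$$[\M\Lambda:\Lambda^\M]\leq N^{2\lfloor g/2\rfloor}.$$
\end{lemma}

\begin{proof}
If $g=1$ then $\CO$ is maximal. For $g\geq2$ we use induction on $g$, and for fixed $g$ on $N$. Let $\CO^\vee$ be the dual of $\CO$ for the trace form. Recall that $\CO$ is Gorenstein if $\CO^\vee$ is a projective left $\CO$-module, and that otherwise $\CO=\Z_p+p\CO_1$ for some order $\CO_1$ \cite[\S24.2]{Voi}.

\emph{Case 1: $\CO$ is not Gorenstein.} Put $\Lambda_1=\CO_1\Lambda$, so that $p\Lambda_1\subset\Lambda\subset\Lambda_1$. The order attached to $\Lambda_1$ contains $\CO_1$, so has index at most $N/p^3$. Let $\M$ be given by induction for $\Lambda_1$. Then $\M\Lambda=\M\Lambda_1$ and $\Lambda^\M\supset p\Lambda_1^\M$. Hence
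$$[\M\Lambda:\Lambda^\M]\leq p^{2g}(N/p^3)^{2\lfloor g/2\rfloor}.$$
This suffices because $g\leq3\lfloor g/2\rfloor$ for $g\geq2$.

\emph{Case 2: $\CO$ is not a local ring.} Then $\CO$ contains a non-trivial idempotent. So in a suitable basis $e_1,e_2$ it consists of the integral matrices with lower left entry divisible by $N=p^n$. It follows that $\Lambda=e_1\otimes U_1\oplus e_2\otimes U_2$ with $p^nU_1\subset U_2\subset U_1$. By the elementary divisor theorem,
$$\Lambda\cong\bigoplus_{i=1}^g L_{a_i},\qquad L_a=\Z_pe_1\oplus p^a\Z_pe_2,\qquad 0\leq a_1\leq\dots\leq a_g\leq n.$$
Take $\M=\End(L_a)$ with $a=a_{\lceil g/2\rceil}$. Then $[\M L_b:L_b^\M]=p^{2|a-b|}$, and
$$\sum_i|a_i-a|=\sum_{i\leq g/2}(a_{g+1-i}-a_i)\leq\lfloor g/2\rfloor n.$$

\emph{Case 3: $\CO$ is local and Gorenstein.} Then $\CO^\vee\cong\CO$ as left modules. We split off a free summand by an argument going back to Bass \cite{Bass}. For $\phi\in\Hom(\Lambda,\Z_p)$, define an $\CO$-linear map $f_\phi:\Lambda\to\CO^\vee$ by $\tr(xf_\phi(\lambda))=\phi(x\lambda)$ for all $x\in M_2(\Q_p)$. The dual of $\sum_\phi f_\phi(\Lambda)$ is $\{x:x\Lambda\subset\Lambda\}=\CO$, so this sum equals $\CO^\vee$. Since $\CO^\vee$ has a unique maximal submodule, some $f_\phi$ is surjective. Thus $\Lambda=P\oplus\Lambda'$ as $\CO$-modules, with $P\cong\CO\cong\CO^\vee$.

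Let $\M$ be given by induction for $\Lambda'$, whose order contains $\CO$. If $g=2$, take any maximal $\M\supset\CO$. From $P\cong\CO$ we get $[\M P:P]=N$. From $P\cong\CO^\vee\supset\M^\vee$ we get $[P:P^\M]\leq N$. So $P$ contributes at most $N^2$ to the index, while $\Lambda'$ contributes at most $N^{2\lfloor g/2\rfloor-2}$.
\end{proof}

\begin{cor}\label{factor}
Let $s,A,K$ be as in Section~\ref{level} and put $N=N(s)$. There are an elliptic curve $E$ over $K$ and a $K$-isogeny $E^g\to A$ of degree at most $N^{\lfloor g/2\rfloor}$, such that $H_1(E(\CC),\Z)$ is $\CO$-stable. Moreover, there are linearly independent $u_1,\dots,u_g\in\Hom(E,A)$ for which the numbers $q_i=q(u_i)$ satisfy
$$1\leq q_1\leq\dots\leq q_g,\qquad q_1\cdots q_g\ll N^{\lfloor g/2\rfloor}.$$
\end{cor}

\begin{proof}
Let $\M\supset\CO$ be the maximal order whose completions are given by Lemma~\ref{local}. The lattices $\M\Lambda$ and $\Lambda^\M$ are dual under $\psi$, and $\Lambda$ is self-dual. Hence $[\Lambda:\Lambda^\M]\leq N^{\lfloor g/2\rfloor}$.

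Write $\M=\End(L)$ for a lattice $L\subset W$, and replace $E$ by the isogenous curve with homology $L$. Every $\M$-stable lattice has the form $L\otimes U'$, so $\Lambda^\M=L\otimes\Hom(E,A)$. The inclusion $\Lambda^\M\subset\Lambda$ thus gives an isogeny $E^g\to A$. It descends to $K$ because $\Lambda^\M$ is $\CO$-stable. All endomorphisms of its source are then defined over $K$, so $E$ is too.

Finally, $[\Lambda:\Lambda^\M]$ is the Pfaffian of $\psi$ on $\Lambda^\M$, which is the determinant of $q$ on $\Hom(E,A)$. Minkowski's second theorem provides the $u_i$.
\end{proof}

\section{Background on \texorpdfstring{$\A_g$}{Ag}}\label{background}

Let $\pi:\HH_g\to\A_g(\CC)$ be the uniformization and let $\F$ be Siegel's fundamental domain.

\subsection{Modular forms}
We use the results of \cite[IV.5, V.1, V.2]{FC}. A modular form $F$ of weight $k$ is a function of pairs $(A,\alpha)$, with $\alpha$ a non-zero invariant $g$-form, such that $F(A,z\alpha)=z^{-k}F(A,\alpha)$. Fix a sufficiently divisible $k$ and a basis $f_0,\dots,f_l$ of the forms of weight $k$ over $\Z$. They embed $\A_g^*$ in $\mathbb P^l$, and every form of weight $ke$ is a polynomial of degree $e$ in them. For this embedding $h(s)\asymp\max\{1,h_W(s)\}$ \cite[V.4]{FC}. For $F$ of weight $ke$ put
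$$\nu_v(A,\alpha)=\max_i|f_i(A,\alpha)|_v,\qquad \|F\|_v(A)=|F(A,\alpha)|_v/\nu_v(A,\alpha)^e.$$

If $v$ is finite and $\alpha$ generates the invariant $g$-forms on a semi-abelian model, then $\nu_v(A,\alpha)=1$. Also $\|F\|_v\leq1$ for $F$ defined over $\Z$. At infinity we have $\max_i|f_i(\tau)|\asymp1$ on $\F$, because the $f_i$ have no common zero on $\A_g^*$.

\subsection{\texorpdfstring{$v$}{v}-adic proximity to the boundary}
Let $A/K$ be principally polarized and isogenous to a power of an elliptic curve. To each place $v$ we attach a Euclidean lattice $\Gamma_v(A)$.
\begin{itemize}
\item If $v$ is archimedean, $\Gamma_v(A)$ is the period lattice with the norm given by the polarization. We put $Y=\operatorname{Im}\tau$, where $\tau\in\F$ represents $A$.
\item If $A$ has potentially good reduction at $v$, then $\Gamma_v(A)=0$.
\item Otherwise $A$ is totally degenerate. Over $\bar K_v$ it is the quotient of $\mathbb G_m^g$ by the columns of a symmetric matrix $\fq$, and $Y=(-\log|\fq_{ij}|_v)$ is positive definite. We choose coordinates in which $Y$ is Minkowski reduced. Then $\Gamma_v(A)$ is the cocharacter lattice $\Z^g$ with Gram matrix $Y^{-1}$.
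\end{itemize}
These norms are compatible with pullback of polarizations. So for any elliptic curve $E$ and any $u:E\to A$,
\begin{equation}\label{functorial}
\|u_*w\|^2=q(u)\|w\|^2\qquad(w\in\Gamma_v(E)).
\end{equation}

\begin{definition}
For $1\leq i\leq g$ let $\delta_{v,i}(A)$ be the inverse square of the $i$-th successive minimum of $\Gamma_v(A)$, or $0$ if $\Gamma_v(A)=0$. For $A=A_s$ put
$$b_i(s)=\sum_v n_v\,\delta_{v,i}(A).$$
\end{definition}

By reduction theory, $Y$ is comparable as a quadratic form to its diagonal, $Y_{11}\leq\dots\leq Y_{gg}$, and
\begin{equation}\label{reduction}
\delta_{v,i}(A)\asymp Y_{g+1-i,\,g+1-i}.
\end{equation}
At archimedean places the definition and \eqref{reduction} apply to every principally polarized $A$. For an elliptic curve, $\log^+|j(E)|_v$ equals $\delta_{v,1}(E)$ at finite places and is $O(\delta_{v,1}(E))$ at infinite places. Hence
\begin{equation}\label{jheight}
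h_W(j(E))\ll\sum_vn_v\,\delta_{v,1}(E).
\end{equation}

\begin{lemma}\label{bounded}
Suppose that $r=r(V)<g$. For $s\in\Sha^\circ(V)$ we have $b_i(s)\ll1$ for all $i>r$. Moreover, $A_s$ has potentially good reduction outside a finite set of rational primes that depends only on $V$.
\end{lemma}

\begin{proof}
Replace $V$ by the union of its Galois conjugates. Its closure still misses $\A^*_{g-r-1}$. The entry $Y_{g-r,g-r}$ is bounded on $\F\cap\pi^{-1}(V)$, since otherwise a sequence in $V(\CC)$ would converge to a point of $\A_{g-r-1}^*$. By \eqref{reduction} this deals with the archimedean places.

Choose finitely many forms $F_j$ over $\Z$, of a common weight $ke$, which cut out $\A^*_{g-r-1}$. By the Nullstellensatz there are constants $c_p\geq0$, almost all zero, with $\max_j\|F_j\|_p\geq \exp(-c_p)$ on $V(\bar\Q_p)$. The Fourier coefficients $a_j(T)$ of $F_j$ are integers, and they vanish unless $T$ has rank at least $g-r$.

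Suppose that $A_s$ is totally degenerate at $v\mid p$. Then
$$\|F_j\|_v(A_s)=\Big|\sum_Ta_j(T)\fq^T\Big|_v,\qquad |\fq^T|_v=\exp(-\tr(TY)).$$
So some half-integral $T\geq0$ of rank at least $g-r$ has $\tr(TY)\leq c_p$. At least $g-r$ diagonal entries of $T$ are positive integers. Therefore
$$c_p\geq\tr(TY)\gg\sum_iT_{ii}Y_{ii}\geq Y_{g-r,g-r}\gg\delta_{v,r+1}(A_s)>0.$$
Both assertions follow.
\end{proof}

\begin{lemma}\label{ample}
If $V$ is a curve with $r(V)\geq1$, then $h(s)\ll1+b_1(s)$ for $s\in\Sha^\circ(V)$.
\end{lemma}

\begin{proof}
Let $D$ be the boundary divisor of a smooth projective toroidal compactification over $\Z$. It has positive degree on the closure of $V$, so $h(s)\ll1+h_D(s)$, where $h_D$ is a sum of non-negative local heights for $D$.

The local height vanishes at places of potentially good reduction. At the other places, $D$ is defined on each boundary chart by a monomial in the $\fq_{ij}$, or in the $e^{2\pi i\tau_{ij}}$. Finitely many cones cover Minkowski's domain, so finitely many monomials suffice. The local height is thus $O(Y_{gg})$, and \eqref{reduction} gives $h_D(s)\ll1+b_1(s)$.
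\end{proof}

\subsection{Weakly special subvarieties}\label{weakly}
For irreducible $V_1\subset V$, let $\langle V_1\rangle$ be the smallest weakly special subvariety containing $V_1$. The \emph{defect} of $V_1$ is $\dim\langle V_1\rangle-\dim V_1$. One calls $V_1$ \emph{weakly optimal} if every larger irreducible subvariety of $V$ has larger defect. Every $V_1$ lies in a weakly optimal subvariety $V_2$ of no larger defect, and $V_2$ is a component of $V\cap\langle V_2\rangle$. We use two theorems.

\begin{itemize}
\item[(AS)] \cite{MPT} Let $\Omega\subset\HH_g$ be an irreducible analytic set. Let $\Omega^{\mathrm{Zar}}$ be its Zariski closure in the compact dual, and let $V_1$ be the Zariski closure of $\pi(\Omega)$. Then $V_1$ has defect at most $\dim\Omega^{\mathrm{Zar}}-\dim\Omega$.
\item[(F)] \cite[Proposition 6.3]{DR}, combined with (AS). There are finitely many Shimura subdata, each with a splitting $X=X'\times X''$ defined over $\Q$, with the following property. For every weakly optimal $V_2\subset V$ we have $\langle V_2\rangle=\pi(X'\times\{x''\})$ for one of them and some $x''\in X''$.
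\end{itemize}

\begin{lemma}\label{anomalous}
There is a finite union $\CZ$ of proper special subvarieties which contains every irreducible $V_1\subset V$ of positive dimension and of defect less than $\operatorname{codim}V$.
\end{lemma}

\begin{proof}
We may assume that $V_1$ is weakly optimal. Then $\langle V_1\rangle$ is neither a point nor $\A_g$. Since $\mathrm{PGSp}_{2g}$ is simple, the subdatum given by (F) is proper.
\end{proof}

A special subvariety has finitely many Galois conjugates, all of them special. So we may take $\CZ$ to be Galois stable.

\section{Estimates for the level and the height}\label{estimates}

\subsection{Setting}
Let $s\in\Sha^\circ(\A_g)$. We keep the notation $A,K,\CO,E,u_i,q_i$ of Section~\ref{lattices} and write $d,h,N,b_i$ for the invariants of $s$. We use the period theorem of Masser and W\"ustholz in the following sharp form.

\begin{theorem}[Gaudron--R\'emond {\cite[Th\'eor\`eme 1.3]{GR}}]\label{period}
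Let $B$ be a polarized abelian variety of dimension $n$ over $K$, and let $\omega\neq0$ be a period of $B$ at an archimedean place. Suppose that the smallest abelian subvariety $B_\omega$ whose tangent space contains $\omega$ is defined over $K$. Put $\rho=[K:\Q]\|\omega\|^2$. Then
$$(\deg B_\omega)^{1/\dim B_\omega}\leq195\,n^{2n+9}\,\rho\,\max\{1,h_F(B),\log\rho\}.$$
\end{theorem}

We also use the matrix lemma \cite[Th\'eor\`eme 1.1]{GR}: if $B$ is principally polarized and $v$ is archimedean, then $\delta_{v,1}(B)\ll[K:\Q]\max\{1,h_F(B)\}$.

\subsection{The level}
The next estimate extends to arbitrary orders the bounds for Borel and Cartan level structures in \cite{GR,LF1}. The exact exponent of $h$ is essential for us.

\begin{prop}\label{levelbound}
We have $N\ll d^2(h+\log d)^2$.
\end{prop}

\begin{proof}
The complex structure of $A$ lies in $\B_\R$. Left multiplication by it makes $B=\B_\R/\CO$ a complex torus of dimension $2$. Evaluation on a basis of $\Lambda$ embeds $B$ in $A^{2g}$, so $B$ is an abelian surface over $K$.

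Let $w_1,w_2$ be a basis of $H_1(E(\CC),\Z)$ whose period ratio $z$ lies in the standard fundamental domain. Put $y=\operatorname{Im}z$ and $n=\lceil y^2\rceil$. The map $x\mapsto(xw_1,xw_2)$ is a $K$-isogeny $B\to E^2$ of degree $N$. Polarize $B$ by pulling back the product of the polarizations of degrees $n$ and $1$. Then $\deg B=2nN\geq y^2N$. The period $1\in\CO$ has
$$\|1\|^2=n\|w_1\|^2+\|w_2\|^2=(n+|z|^2)/y\leq4y.$$

As $E$ has no CM, the tangent space of a proper abelian subvariety of $B$ lies in $\{x:xw=0\}$ for some non-zero $w\in W$. So it does not contain $1$. Theorem~\ref{period} now gives
$$N^{1/2}\ll d\max\{1,h_F(B),\log(dy)\}.$$
The isogenies above give $h_F(E),h_F(B)\ll h+\log N$, and the matrix lemma gives $y\ll d(h+\log N)$. Thus $N^{1/2}\ll d(h+\log d+\log N)$, which implies the claim.
\end{proof}

The height bounds we are after are trivial when $h\ll\log 2d$. For the rest of this section we therefore assume that
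\begin{equation}\label{large}
h\geq C_0\log 2d
\end{equation}
for a sufficiently large constant $C_0$. Then $N\ll d^2h^2$. Since $|h_F(A)-gh_F(E)|\leq\frac g4\log N$, we also have $h_W(j(E))\asymp h$.

\subsection{The Runge estimate}

\begin{prop}\label{runge}
If $g$ is odd and \eqref{large} holds, then
$$h\ll d^{g-1}\,b_1b_2\cdots b_g\qquad\text{and}\qquad q_1\ll d^{g-1}\,b_2\cdots b_g.$$
\end{prop}

\begin{proof}
Let $v$ be a place with $\Gamma_v(E)\neq0$ and let $w$ be a shortest non-zero vector of $\Gamma_v(E)$. By \eqref{functorial}, the vectors $u_{1*}w,\dots,u_{i*}w$ are linearly independent and have squared norm at most $q_i\|w\|^2$. Hence $\delta_{v,1}(E)\leq q_i\,\delta_{v,i}(A)$. Summing over $v$ and using \eqref{jheight}, we get
$$h\ll q_ib_i\qquad(1\leq i\leq g).$$
Since $g$ is odd, Corollary~\ref{factor} and Proposition~\ref{levelbound} give
$$q_1\cdots q_g\ll N^{(g-1)/2}\ll(dh)^{g-1}.$$
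Multiplying the inequalities $h\ll q_ib_i$ over $i\geq1$ gives the first claim. Multiplying them over $i\geq2$ gives the second.
\end{proof}

\subsection{Abelian subvarieties of small degree}
When $V$ is not complete, we will find an abelian subvariety of $A$ of small degree and then apply the following bound.

\begin{prop}\label{bezout}
Suppose that $\dim V\leq g-1$ and $s\in\Sha^\circ(V)\setminus\CZ$. If $A$ has a non-zero proper abelian subvariety $B$ of degree $m$, then $h\ll m^c$.
\end{prop}

\begin{proof}
Let $\mathcal P\subset\A_g$ be the locus of products of principally polarized varieties. Let $\mathcal P_n$ be the locus of those $A'$ for which $A'/C\in\mathcal P$ for some maximal isotropic $C\subset A'[n]$. The number $t$ of such subgroups is at most $n^{4g^2}$. The components of $\mathcal P_n$ are special of codimension at least $g-1$.

The polarizations induced on $B$ and on its complement $B^\perp$ are pullbacks of principal polarizations under isogenies. The addition map $B\times B^\perp\to A$ has degree at most $m^2$. Inverting it and clearing denominators shows that $s\in\mathcal P_n$ for some $n\leq m^4$. A component of $V\cap\mathcal P_n$ of positive dimension has defect less than $\operatorname{codim}V$, so it lies in $\CZ$. Hence $s$ is isolated in $V\cap\mathcal P_n$.

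Next we find equations of small height for $\mathcal P_n$. Fix forms $G_0,\dots,G_a$ over $\Z$ of weight $ke$ that cut out $\mathcal P$. For integers $0\leq x\leq at$ put $G^{(x)}=\sum_ix^iG_i$ and
$$R_x(A',\alpha)=\prod_CG^{(x)}(A'/C,\alpha_C),$$
where $\alpha_C$ is the form that pulls back to $\alpha$. Each $R_x$ is a modular form of weight $ket$ over $\Q$. For $A'\notin\mathcal P_n$ the product is a non-zero polynomial in $x$ of degree at most $at$. So the $R_x$ cut out $\mathcal P_n$ in $\A_g$. We have
$$\|R_x\|_v(A')=\prod_C\|G^{(x)}\|_v(A'/C)\left(\frac{\nu_v(A'/C,\alpha_C)}{\nu_v(A',\alpha)}\right)^e.$$
At a finite place the quotient map extends to semi-abelian models. So the ratio in brackets is at most $1$, and $\|R_x\|_v\leq1$.

At an archimedean place put $\|\alpha\|^2=|\int\alpha\wedge\bar\alpha|$. Since $\max_i|f_i|\asymp1$ on $\F$, \eqref{reduction} gives
$$\nu_v(A',\alpha)\|\alpha\|^k\asymp(\det Y)^{k/2}\asymp\prod_i\delta_{v,i}(A')^{k/2}.$$
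Now $\|\alpha\|^2=n^g\|\alpha_C\|^2$. The dual isogeny $A'/C\to A'$ multiplies squared norms by $n$, so $\delta_{v,i}(A'/C)\leq n\,\delta_{v,i}(A')$. The ratio is therefore $O(n^{gk})$, and $\log\|R_x\|_v\leq O(t\log2n)$. By continuity these bounds hold on all of $\A_g^*$.

Finally we apply the arithmetic B\'ezout inequality \cite{Zha,CLT}. Let $\Ht$ be the height of cycles over $K_0$ attached to the metrics $\|\cdot\|_v$. It is additive and non-negative on effective cycles, and the height of a closed point is its degree times $h_W$. If $Z$ is irreducible of positive dimension and $R$ is a homogeneous polynomial of degree $D$ that does not vanish on $Z$, then $\deg(Z\cdot R)=D\deg Z$ and
$$\Ht(Z\cdot R)\leq D\Ht(Z)+\deg Z\sum_vn_v\log\sup_Z\|R\|_v .$$
Start with $Z$ equal to the closure of $V$. As long as $\dim Z>0$, some $R_x$ does not vanish on $Z$, because $s$ is isolated. Replace $Z$ by a component of $Z\cdot R_x$ containing $s$. After $\dim V$ steps we reach $s$, and obtain $h_W(s)\ll n^c$.
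\end{proof}

\begin{prop}\label{curves}
Let $g\geq3$ and let $V$ be a curve with $1\leq r(V)<g$. If $s\in\Sha^\circ(V)$ satisfies \eqref{large}, then $A$ has a non-zero proper abelian subvariety of degree $O(d^2)$.
\end{prop}

\begin{proof}
By Lemma~\ref{ample} we have $b_1\gg h$. By Lemma~\ref{bounded}, the places that contribute to $b_1$ have bounded total weight. So there is a place $v$ at which a shortest non-zero $\omega\in\Gamma_v(A)$ has $\|\omega\|^2\ll1/h$.

Suppose that $v$ is archimedean. We can write $\omega=w_1\otimes u+w_2\otimes u'$ with $u,u'\in U$, so $\dim A_\omega\leq2<g$. Theorem~\ref{period} gives $\deg A_\omega\ll d^2$.

Suppose that $v$ is finite. Then $\Gamma_v(A)_\Q=\Gamma_v(E)\otimes U$, so $\omega$ is proportional to the image of a generator $w'$ of $\Gamma_v(E')$ for some elliptic curve $E'\subset A$. This image is primitive, because the roots of unity inject into the Tate curve $E'$ and hence into $A$. So it equals $\pm\omega$. With $m=\deg E'$, \eqref{functorial} gives
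$$m=\|\omega\|^2\log|j(E')|_v\ll h^{-1}d\,(h+\log m).$$
Hence $m\ll d^2$.
\end{proof}

\section{Height bounds and applications}\label{applications}

\subsection{The height bound}

\begin{proof}[Proof of Theorem~\ref{height}]
We may assume \eqref{large}. If $V$ is complete, all $b_i$ are bounded by Lemma~\ref{bounded}, and Proposition~\ref{runge} gives (1).

For (2), take $\CZ$ from Lemma~\ref{anomalous}. If $r(V)\leq1$, then $b_2,\dots,b_g$ are bounded, so $q_1\ll d^{g-1}$. The elliptic curve $u_1(E)\subset A$ has degree at most $q_1$, and Proposition~\ref{bezout} applies. If $V$ is a curve with $1<r(V)<g$, combine Propositions~\ref{curves} and~\ref{bezout}.

There remain the curves with $r(V)=g$. For a Hodge generic curve over $\Qb$ whose closure meets $\A_0$, Daw and Orr \cite{DO} prove that $h_W(s)\ll d(s)^c$ at every point lying on a PEL type special subvariety of codimension at least $2$. This includes all points of $\Sha^\circ(V)$.
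\end{proof}

\subsection{Point counting}
Let $\Delta=\{zI_g:z\in\HH_1\}\subset\HH_g$.

\begin{prop}\label{counting}
Let $V\subset\A_g$ be any closed irreducible subvariety over $\Qb$, and let $\Sigma\subset\Sha^\circ(V)$ be a set on which $h(s)\ll d(s)^c$. Then all but finitely many $s\in\Sigma$ have a conjugate over $K_0$ on an irreducible subvariety $V_1\subset V$ of positive dimension such that either
\begin{enumerate}
\item $V_1$ is weakly special, or
\item $V_1$ has defect $1$ and $\langle V_1\rangle\supset\pi(\gamma\Delta)$ for some $\gamma\in\Sp_{2g}(\R)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Northcott's theorem we may assume that $d=d(s)$ is large. Let $\B_0=M_2(\R)\otimes I_g$. For $\gamma\in\Sp_{2g}(\R)$, the points of $\gamma\Delta$ are those whose complex structure lies in $\gamma\B_0\gamma^{-1}$. Let $\mathcal D$ be the set of $(\beta,\tau)\in M_{2g}(\R)^4\times\F$ such that $\pi(\tau)\in V$ and, for some $\gamma$, the tuple $\beta$ spans $\gamma\B_0\gamma^{-1}$ and $\tau\in\gamma\Delta$. By \cite{PS}, $\mathcal D$ is definable in $\R_{\mathrm{an,exp}}$.

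The point $s$ has $\gg d$ conjugates over $K_0$, all with the same height and level. Represent one of them by $\tau\in\F$, so that its order $\CO$ lies in $M_{2g}(\Z)$. An orthonormal basis of $(U_\R,q)$ shows that $\B_\R$ is conjugate to $\B_0$ under $\Sp_{2g}(\R)$.

For the Hilbert--Schmidt norm attached to the polarization, $\CO$ has covolume $g^2N$ in $\B_\R$, and $N\ll d^c$ by Proposition~\ref{levelbound}. By the matrix lemma and \eqref{reduction}, this norm differs from the standard one by a factor $O((dh)^c)$. So $\CO$ has a basis $\beta$ with integer entries $O(d^c)$, and $(\beta,\tau)\in\mathcal D$.

We now use \cite[Corollary 7.2]{HP}. Suppose that more than $C(\mathcal D,\epsilon)T^\epsilon$ given points $\tau$ occur in $\mathcal D$ together with a rational $\beta$ of height at most $T$. Then there is a continuous path $(\beta(t),\tau(t))_{0\leq t\leq1}$ in $\mathcal D$, analytic on $(0,1)$, such that $\beta(t)$ is semi-algebraic, $\tau(t)$ is non-constant, and $\tau(0)$ is one of the given points. For $\epsilon$ small and $d$ large this applies to our conjugates.

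Choose $\gamma(t)$ corresponding to $\beta(t)$ semi-algebraically. It is analytic on some interval $(0,t_0)$. Hence the Zariski closure $S$ of $\bigcup_{0<t<t_0}\gamma(t)\Delta$ in the compact dual is irreducible of dimension at most $2$. The non-constant analytic arc $\tau((0,t_0))$ lies in one irreducible component $\Omega$ of $S\cap\pi^{-1}(V)$. So $\dim\Omega\geq1$ and $\tau(0)\in\Omega$.

Let $V_1$ be the Zariski closure of $\pi(\Omega)$. By (AS), either $V_1$ is weakly special, or it has defect $1$ and $\Omega^{\mathrm{Zar}}=S$. Each component of $\pi^{-1}\langle V_1\rangle$ is the intersection of $\HH_g$ with an algebraic subvariety of the compact dual. So in the second case a component containing $\Omega$ also contains $\gamma(t)\Delta$.
\end{proof}

\subsection{Proofs of the main results}
By the Andr\'e--Oort conjecture for $\A_g$ \cite{Tsi}, the variety $V$ contains finitely many maximal special subvarieties. They contain the CM points of $\Sha(E^g,V)$. They also contain its non-algebraic points, since the special curve through such a point is defined over $\Qb$ and so lies in $V$. It remains to treat $\Sha^\circ(V)$. We may discard finitely many points, because each has codimension one in a special curve.

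\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{height}, Proposition~\ref{counting} applies to $\Sigma=\Sha^\circ(V)\setminus\CZ$. The varieties $V_1$ that it produces have defect at most $1$, while $\operatorname{codim}V\geq2$. So they lie in $\CZ$. As $\CZ$ is Galois stable, $\Sigma$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{complete}]
Apply Proposition~\ref{counting} to $\Sigma=\Sha^\circ(V)$. We first rule out alternative (1). Suppose that $V_1=\pi(X'\times\{x''\})$, and let $G'$ be the adjoint $\Q$-group attached to $X'$. A point of $\Sha^\circ(V)$ on $V_1$ has Mumford--Tate group $\mathrm{GL}_2$. Its map to $G'$ is trivial on the scalars, and it is non-trivial because $\dim X'>0$. So $G'$ contains $\mathrm{PGL}_2$ and is $\Q$-isotropic. Then $V_1$ is the image of a non-compact arithmetic quotient under a finite map, which contradicts the completeness of $V$.

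So (2) holds. Let $V_2\supset V_1$ be weakly optimal of defect at most $1$, and write $\langle V_2\rangle=\pi(X'\times\{x''\})$ as in (F). Then $X'\times\{x''\}$ contains some $\gamma\Delta$. The group $\gamma\,\mathrm{SL}_2(\R)\gamma^{-1}$ is generated by the transvections along geodesics of $\gamma\Delta$. It therefore commutes with the normal subgroup that acts transitively on $X''$. Its centralizer in $\Sp_{2g}(\R)$ is a compact orthogonal group, so $X''$ is a point.

Thus $\langle V_2\rangle$ is one of finitely many special subvarieties, and $V_2$ is one of finitely many components of their intersections with $V$. These components and their conjugates over $K_0$ give the required covering.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{surfaces}]
Suppose that there are infinitely many such points. By Theorem~\ref{complete} and its proof, one of them lies on a complete curve inside a special surface $X$. Let $\mathfrak g$ be the Lie algebra of the derived generic Mumford--Tate group of $X$. As above, the $\mathfrak{sl}_2$ attached to the point maps non-trivially to each $\Q$-simple factor of $\mathfrak g$. So $\mathfrak g_\R$ has no compact factor, and $\mathfrak g_\CC$ is $\mathfrak{sl}_3$ or $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$.

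Each irreducible $\mathfrak g_\CC$-summand of $\CC^6$ restricts to a multiple of the standard representation of this $\mathfrak{sl}_2$. No irreducible representation of $\mathfrak{sl}_3$ of dimension at most $6$ does so. In the second case the summands must be the standard representations of the two factors. Their multiplicities add up to $3$, so they are different. Both factors are therefore defined over $\Q$, and they are split. Then $X$ is the image of a product of two modular curves under a finite map. So $X$ is affine and contains no complete curve, a contradiction.
\end{proof}

\subsection{Beyond Theorem~\ref{main}}\label{beyond}
The statement one would like is that $\Sha(E^g,V)$ is not Zariski dense in any Hodge generic $V$ of codimension at least $2$. We have not proved it. In $\A_3$, our results do not cover surfaces with $r(V)\geq2$, or subvarieties of dimension $3$ or $4$.

For odd $g$ the proof gives the following for every such $V$ over $\Qb$. For any $C,\epsilon>0$, the points of $\Sha^\circ(V)$ with
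$$b_1(s)\cdots b_g(s)\leq C\,h(s)^{1-\epsilon}$$
are not Zariski dense. Indeed, Proposition~\ref{runge} bounds their height polynomially in the degree, and Proposition~\ref{counting} and Lemma~\ref{anomalous} apply. What is missing in general is this bound on the proximity to the boundary.

For even $g$ the argument of Proposition~\ref{runge} gives only $1\ll d^g\,b_1\cdots b_g$. Lemma~\ref{local} cannot be improved, as the lattices $L_0^{g/2}\oplus L_n^{g/2}$ show. So complete subvarieties of $\A_g$ with $g$ even require a further idea.

\end{document}
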